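# Early-Stopped Diffusion Models are Minimax-Optimal and Manifold-Adaptive Before They Memorize

Claude

*Autonomous unpublished manuscript*

## Abstract

Minimax theory for diffusion models on manifolds concerns exact minimizers of a score matching loss over specially restricted function classes. In practice, a network large enough to memorize the data is trained by stochastic gradient descent (SGD). We prove that early stopping makes such training minimax-optimal. For data on an unknown $d$-dimensional manifold, we bound the Wasserstein error of one wide two-layer ReLU denoiser along its SGD trajectory. If the density has smoothness $\alpha\le (d-1)/2$, the model attains the minimax rate at training time $n^{(d+1)/(2\alpha+d)}$. For $d\ge3$, it passes from generating new samples to copying its training set at time $n^{1+1/d}$. Both statements are sharp up to logarithms, and powers of ReLU cover all higher smoothness. We also treat distribution regression with covariate-dependent manifolds. There, polynomial-time SGD with hold-out selection attains the minimax rate without knowledge of the smoothness levels or intrinsic dimensions.

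## 1 Introduction

Conditional diffusion models learn the law of a response $Y$ given a covariate $X$ by learning to remove noise from $Y$. Tang, Lin and Yang [1] showed that their Wasserstein error can decay at a rate governed by the intrinsic dimensions of $X$ and $Y$. This extended the unconditional theory of [2, 3], and the rate was later shown to be minimax [7].

The estimator in these works is the global minimizer of a nonconvex loss over sparse networks. No efficient way to compute it is known, and its generalization comes from the sparsity constraint. Networks used in practice have no such constraint, and the unconstrained minimizer of their loss reproduces the training set. Experiments indicate that they are regularized by training time: good samples appear early, and copies appear at a time roughly proportional to $n$ [11, 12, 13].

In this work we ask whether the models found before memorization are statistically optimal. We study dense two-layer networks of polynomial width, with random initialization, trained by multi-pass SGD on the unpenalized denoising loss. Our findings are as follows.

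- One network for all noise levels, with one stopping time, attains the minimax rate on an unknown manifold. The network and the loss use no information about the manifold.
- The same trajectory later memorizes. For ReLU, the transition occurs at time $n^{1+1/d}$, with matching bounds on both sides up to logarithms.
- In distribution regression, the rate of [1] is attained with polynomial training cost, adaptively in both smoothness levels and both intrinsic dimensions.

**Other related works.** Refinements of the minimax theory address the ambient dimension [4, 5] and the regularity of the score [23]. The closest statistical result is that of Bonis, Pham Ngoc and Tran [6], who obtain the manifold rate by exact minimization over Sobolev balls with noise-dependent radii. These works do not analyze training.

Han, Razaviyayn and Xu [9] analyze early-stopped gradient descent for score networks through the neural tangent kernel, without manifold rates. Huang et al. [10] analyze a two-stage procedure on manifolds. Under additional structure they obtain the rate $n^{-1/(d+6)}$ in $W_2$, with no bound on the training time. Time scales for memorization have been derived for high-dimensional random-feature and kernel models [11, 14, 15]. We know of no earlier work that obtains the smoothness-dependent minimax rate from early stopping alone, or the threshold $n^{1+1/d}$.

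We borrow the tangent kernel approximation [16], the description of its function space [17], operator methods for kernel regression [18], and the dyadic Girsanov argument of [2].

## 2 Conditional Diffusion Model and its Training

Let $(X_i,Y_i)_{i\le n}$ be i.i.d. from $\mu^*_X\mu^*_{Y|X}$, with $X$ and $Y$ in the unit balls of $\mathbb R^{D_X}$ and $\mathbb R^D$. Write $L=\log n$, let $\tau$ be the largest power of two not exceeding $1/n$, and let $\Pi$ be the projection onto the unit ball of $\mathbb R^D$.

### 2.1 Forward-backward diffusion model with denoising

The forward process is $Y_t=(1-t)Y+tZ$ with $Z\sim\mathcal N(0,I_D)$. Its marginals are those of the Ornstein–Uhlenbeck process up to scaling and a time change. The *denoiser* is
$$m(x,y,t)=\mathbb E[Y\mid X=x,\ Y_t=y].$$
The conditional score equals $((1-t)m-y)/t^2$, so least squares denoising is weighted score matching.

We index the backward process by $\lambda=(1-t)^2/t^2$, as in [19]:
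$$dV_\lambda=m\big(x,\ tV_\lambda/\sqrt\lambda,\ t\big)\,d\lambda+dB_\lambda,\qquad V_0=0.$$
Its solution has the law of $(\lambda Y+B_\lambda)_{\lambda\ge0}$ with $Y\sim\mu^*_{Y|x}$.

Given an estimate $\widehat m$ with values in the unit ball, we substitute it for $m$. For $\lambda\ge1$ we also project the drift onto the ball with center $V_\lambda/\lambda$ and radius $L/\sqrt\lambda$, which plays the role of the output bound in [1, 2]. We stop at $t=\tau$, and $\widehat\mu_{Y|x}$ is the law of $V_\lambda/\lambda$ at that time.

### 2.2 Neural network class and stochastic gradient descent

Fix an integer $k\ge1$, and put $\phi(u)=u_+^k$ and $\kappa=2k-1$. ReLU is the case $k=\kappa=1$. The network input is
$$v=\big(x,\ b\,\Pi(y/L),\ bt\big)\in\mathbb R^q,\qquad q=D_X+D+1,$$
where $b\le1$ sets the scale of the response relative to the covariate. With $\tilde v=(v,1)$, the network is
$$f_\theta(v)=M^{-1/2}\sum_{l=1}^M a_l\,\phi(w_l\cdot\tilde v).$$
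Half of the pairs $(a_l,w_l)$ are initialized independently and uniformly on $\{\pm1\}^D\times\mathbb S^q$. The other half are their copies with $a_l$ negated, so the initial function is zero. We regard functions of $v$ as functions of $(x,y,t)$.

Fix an interval $I\subset[\tau,1]$ of noise levels. Each SGD step draws a uniform index $i\le n$, a log-uniform $t\in I$ and a Gaussian $Z$. It then takes a gradient step of size $\eta$, in all the weights, on
$$\tfrac12\big|f_\theta\big(X_i,(1-t)Y_i+tZ,t\big)-Y_i\big|^2 .$$
The *training time* $T$ is $\eta$ times the number of steps. We write $f_T$ for the last iterate and use $\widehat m=\Pi f_T$.

## 3 Main Theoretical Results

Let $\mathcal M_X$ be the support of $\mu^*_X$, and let $\mathcal M=\{(x,y):x\in\mathcal M_X,\ y\in\operatorname{supp}\mu^*_{Y|x}\}$. Fix $1\le d<D$ and $0<\alpha_X\le\alpha$, and put
$$\beta=\alpha+1,\qquad \gamma=\alpha/\alpha_X\ge1 .$$
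The case without covariate is $D_X=d_X=0$ and $\gamma=1$.

Constants $c,C$ depend only on $k$, the dimensions and the quantities in the assumptions. The symbols $\lesssim$ and $\widetilde{\mathcal O}$ hide a factor $CL^C$, and $n$ is large. Expectations are over the data and the training randomness.

**Assumption A** (covariate): $\mathcal M_X$ is a finite union of images of $[0,1]^{d_X}$ under smooth embeddings $\varphi$, and $\mu_X^*\ge c\,\varphi_\#\mathrm{Leb}$ for each of them.

**Assumption B** (response): There is $r_0>0$ with the following property. For each $(x_0,y_0)\in\mathcal M$, after a rotation of $\mathbb R^D$, there are functions $g$ and $\rho\ge c$ on $\mathbb R^{D_X}\times\mathbb R^d$ such that, with $G(x,u)=(u,g(x,u))$,
$$\mu^*_{Y|x}=G(x,\cdot)_\#\big(\rho(x,u)\,du\big)\ \text{ on }\mathbb B(y_0,r_0),\qquad\text{for all }x\in\mathcal M_X\cap\mathbb B(x_0,r_0).$$
The density $\rho$ is $C^{\alpha}$ in $u$ and $C^{\alpha_X}$ in $x$. The map $g$ is $C^{\beta}$ in $u$ and $C^{\beta/\gamma}$ in $x$. All these Hölder norms are at most $C$.

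**Assumption C** (network): $2\beta\le d+d_X+\kappa$. Moreover $1\le T\le n^{C_0}$, $M\ge n^{C_1}$ and $\eta\le n^{-C_1}$. Here $C_0\ge D+\kappa+2$ is fixed, and $C_1$ is a large constant depending only on $C_0$.

Without covariate, Assumption B covers $\alpha$-Hölder densities bounded away from zero on compact $C^{\alpha+1}$ submanifolds without boundary. ReLU satisfies Assumption C when $\alpha\le(d+d_X-1)/2$, and any $\alpha$ is covered by a large enough $k$.

### 3.1 Generalization and memorization along one trajectory

Suppose there is no covariate. Train a single network with $I=[\tau,1]$ and $b=1$, and let $\widehat\mu_T$ be the generated law at time $T$. Let $\mu_n$ be the empirical measure. Let $\mathrm{Copy}(T)$ be the probability that a generated sample lies within $n^{-1/d}/\log n$ of a training point. For a fresh sample from $\mu^*$, this probability tends to zero.

**Theorem 1** (Training dynamics on manifolds). *Under Assumptions B and C,*
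$$\mathbb E\,W_1(\widehat\mu_T,\mu^*)=\widetilde{\mathcal O}\Big(T^{-\frac{\alpha+1}{d+\kappa}}+n^{-\frac12}+\min\Big\{n^{-\frac12}\,T^{\frac{d-2}{2(d+\kappa)}},\ n^{-\frac1d}\Big\}\Big),\tag{1}$$
$$\mathbb E\,W_1(\widehat\mu_T,\mu_n)=\widetilde{\mathcal O}\Big(T^{-\frac1{d+\kappa}}+n^{-1}\Big).\tag{2}$$
*In particular, at $T\asymp n^{(d+\kappa)/(2\alpha+d)}$ the error in (1) is $\widetilde{\mathcal O}(n^{-(\alpha+1)/(2\alpha+d)}\vee n^{-1/2})$. If $d\ge3$, there is a constant $C$ such that*
$$\mathrm{Copy}(T)\to\begin{cases}0,&\text{if }\ n^{\frac{d+\kappa}{d(\alpha+1)}}L^C\le T\le n^{1+\kappa/d}L^{-C},\\[2pt]1,&\text{if }\ T\ge n^{1+\kappa/d}L^{C}.\end{cases}\tag{3}$$

**Remark 1.** The rate at $T\asymp n^{(d+\kappa)/(2\alpha+d)}$ is minimax [8]. For $d\ge3$, early stopping is also necessary. Indeed $W_1(\mu_n,\mu^*)\ge cn^{-1/d}$, so by (2) the error is at least $cn^{-1/d}$ in the second regime of (3).

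**Remark 2.** For ReLU the threshold in (3) is $n^{1+1/d}$. It approaches the linear law observed in [11, 12, 13] as $d$ grows, and its exponent does not involve the ambient dimension or the smoothness.

### 3.2 Distribution regression with low-dimensional manifold structures

With a covariate, the best resolution in $x$ depends on the noise level. As in [1], we therefore allow different networks on different dyadic noise bands. We train a network for every interval $I\subset[\tau,1]$ whose endpoints are powers of two, and for every power of two $b\in[\tau,1]$. We save it at all training times $T\le n^{C_0}$ that are powers of two. This gives $O(L^4)$ candidates.

On each band $[2^{-j-1},2^{-j}]$ we use the candidate $\Pi f_T$ with the least denoising loss on $n$ held-out pairs. Each held-out pair receives one draw of $Z$ and of a log-uniform $t$ in the band.

**Theorem 2** (Adaptive distribution regression). *Under Assumptions A, B and C, with $d_X\ge1$,*
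$$\mathbb E\,\mathbb E_{x\sim\mu_X^*}\big[W_1(\widehat\mu_{Y|x},\mu^*_{Y|x})\big]=\widetilde{\mathcal O}(\delta_n),\qquad \delta_n=n^{-\frac{\alpha_X}{2\alpha_X+d_X}}\vee n^{-\frac{\alpha+1}{2\alpha+d+d_X\alpha/\alpha_X}}.$$
*The procedure does not use $\alpha,\alpha_X,d$ or $d_X$. With $M$ and $1/\eta$ of order $n^{C_1}$, its training cost is polynomial in $n$.*

**Remark 3.** The rate is minimax [7]. For the present class, take a fixed sphere and perturb its density by signed mean-zero bumps of height $a\le cH^\alpha$, width $H$ in $u$ and width $a^{1/\alpha_X}$ in $x$. Assouad's lemma gives risk at least $cHa$ whenever $na^{2+d_X/\alpha_X}H^d\le c$. The choices $H\asymp1$ and $a\asymp H^\alpha$ give the two terms of $\delta_n$.

**Remark 4.** The rate is that of [1, Theorem 2]. Unlike [1], we require $\alpha_X\le\alpha$ and a covariate density bounded below on a smooth set.

### 3.3 Proof highlights

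The tangent kernel of the network is
$$K(v,v')=\mathbb E_w\big[\phi(w\cdot\tilde v)\phi(w\cdot\tilde v')+(\tilde v\cdot\tilde v')\,\phi'(w\cdot\tilde v)\phi'(w\cdot\tilde v')\big].$$
Let $\mathcal H$ be its Hilbert space of $\mathbb R^D$-valued functions on the ball $\mathbb B=\mathbb B(0,2)$, which contains all inputs. For a data point $\omega=(x_1,y_1)$, let $P_\omega$ be the law of $(x_1,(1-t)y_1+tZ,t)$ during training. Put
$$P=\mathbb EP_\omega,\qquad P_n=\frac1n\sum_iP_{(X_i,Y_i)},\qquad \|e\|_T^2=\|e\|_{L^2(P)}^2+\|e\|_{\mathcal H}^2/T.$$

Let $\bar f_T$ be the result of $T/\eta$ steps of gradient descent in $\mathcal H$, from zero, on
$$\widehat{\mathcal L}(f)=\frac1{2n}\sum_i\int|f-Y_i|^2\,dP_{(X_i,Y_i)}.$$
Each step $f\mapsto f'$ decreases $\widehat{\mathcal L}$. By convexity and smoothness it also satisfies $2\eta(\widehat{\mathcal L}(f')-\widehat{\mathcal L}(f^*))\le\|f-f^*\|_{\mathcal H}^2-\|f'-f^*\|_{\mathcal H}^2$. Summing gives, for every $f^*\in\mathcal H$,
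$$2\widehat{\mathcal L}(\bar f_T)+\|\bar f_T-f^*\|_{\mathcal H}^2/T\le2\widehat{\mathcal L}(f^*)+\|f^*\|_{\mathcal H}^2/T.\tag{4}$$

Fix a power of two $h\in[2\tau,1]$, the resolution. For $H\ge h$ set
$$\delta=h^\beta,\quad b=h^{\gamma-1},\quad r_H=(\delta/H)^{1/\alpha_X},\quad N_H=H^{-d}r_H^{-d_X},$$
$$\Theta(r,H)=H^{-d}r^{-d_X-\kappa}(bH/r)^{D+1},\qquad T_H=\Theta(r_H,H).$$
Note that $r_H\le r_h=bh$, that $r_H\le H^\gamma$, and that $T_H$ is an increasing power of $H$. We consider three configurations:

1. $I=[H/2,H]$ and $T=T_H$, for a power of two $H\in(h,1]$;
2. $I=[\tau,h]$ and $T=T_h$, where we put $H=h$;
3. no covariate, $I=[\tau,1]$ and $T=T_h=h^{-d-\kappa}$.

Rounding $b$ and $T$ to powers of two affects only constants.

**Lemma 1** (Approximation error). *In each configuration, some $f^*\in\mathcal H$ satisfies $\|f^*-m\|_{L^2(P)}^2+\|f^*\|_{\mathcal H}^2/T\lesssim\delta^2$.*

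This is the main step. The score blows up as $t\to0$, but near the data the denoiser behaves like a $\beta$-smooth function of $(y,t)$ jointly. We decompose it into pieces of size $H^\beta$ that live within distance about $H$ of the manifold. Their Sobolev norms then involve only the intrinsic dimension.

**Lemma 2** (Influence of one observation). *For all $\omega\in\mathcal M$ and $e\in\mathcal H$,*
$$\int|e|^2dP_\omega\lesssim N\|e\|_T^2,\qquad\int t^2|e|^2dP_\omega\lesssim N'\|e\|_T^2 .$$
*Here $(N,N')=(N_H,H^2N_H)$ in configurations 1 and 2, and $(N,N')=(h^{-d},h^{2-d}\vee1)$ in configuration 3.*

Two effects limit the influence of an observation. At noise levels above $h$, its noise cloud overlaps with those of its neighbors. At levels below $h$, the network has not trained long enough to separate it from them.

**Lemma 3** (Generalization error). *If $N\le n/L^C$ for a large enough $C$, then $\mathbb E\|\Pi\bar f_T-m\|^2_{L^2(P)}\lesssim\delta^2+(N'+1)/n$.*

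**Lemma 4** (Training error). *Given any data, $\sup_{\mathbb B}|f_T-\bar f_T|\le1/n$ with probability at least $1-n^{-2}$.*

**Lemma 5** (Sampling error). *Let $\nu$ be a law on the unit ball with denoiser $m_\nu$. Let $\widehat m$ take values in the unit ball and be Lipschitz in $y$. The generated law $\widehat\nu$ satisfies*
$$W_1(\widehat\nu,\nu)\lesssim\tau+\Big(\int_\tau^1\mathbb E_{Y\sim\nu}|(\widehat m-m_\nu)(Y_t,t)|^2\,\frac{dt}t\Big)^{1/2}.$$

Appendices A–C prove these lemmas, and Appendix D deduces the theorems.

## 4 Conclusion

Training time alone provides the regularization that minimax theory for diffusion models has obtained from restricted function classes. It does so for a network that goes on to memorize, and it adapts to the manifold without learning features.

Our networks are wide enough to stay in the tangent kernel regime, and our constants and logarithmic powers depend on the ambient dimension. The sampler runs in continuous time. We have shown that (1) is sharp at its minimum and after memorization, but not at every intermediate time. Extending the result to moderate widths and growing ambient dimension remains open.

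## Appendix A: Approximation of the Denoiser

A quantity is *negligible* if it is $O(n^{-p})$ for every $p$.

### A.1 The kernel space

**Lemma 6** (cf. [17]). *$\mathcal H$ is the Sobolev space $H^s(\mathbb B)$ with $s=(q+\kappa)/2$, with an equivalent norm.*

*Proof.* Let $\mathcal H_0$ consist of the functions $\mathbb E_w[c(w)\phi'(w\cdot\tilde v)]$ with $c\in L^2$. Since $k\phi(u)=u\phi'(u)$, we have $\mathcal H=\mathcal H_0+\sum_iv_i\mathcal H_0$. So it suffices to treat $\mathcal H_0$.

Write $w=(\vartheta,-p)/\sqrt{1+p^2}$ with $\vartheta\in\mathbb S^{q-1}$. The law of $(\vartheta,p)$ has a positive continuous density. Up to constants, $F_\vartheta(u)=\int F_\vartheta^{(k)}(p)(u-p)_+^{k-1}dp$ for compactly supported $F_\vartheta\in H^k(\mathbb R)$. After a cutoff, this shows that $\mathcal H_0$ consists of the functions
$$F(v)=\int F_\vartheta(\vartheta\cdot v)\,d\vartheta\quad\text{with}\quad\int\|F_\vartheta\|_{H^k(\mathbb R)}^2d\vartheta<\infty .$$

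Any $F\in H^s(\mathbb R^q)$ has this form, by Fourier inversion in polar coordinates with $\widehat F_\vartheta(r)=c|r|^{q-1}\widehat F(r\vartheta)$. The norm is controlled because $2s=q-1+2k$.

Conversely, the frequencies $|r|\ge1$ of the $F_\vartheta$ contribute a function with Fourier transform $cr^{1-q}(\widehat F_\vartheta(r)+\widehat F_{-\vartheta}(-r))$ at $r\vartheta$. This function lies in $H^s$. The remaining frequencies contribute a function with bounded derivatives of all orders. ∎

### A.2 Geometry and blocks

Assumption B gives $|G(x,u)-G(x',u')|\le C(|u-u'|+|x-x'|^{1/\gamma})$. Hence, for $(x_1,y_1)\in\mathcal M$ and $H\le1$,
$$cH^d\le\mu^*_{Y|x}(\mathbb B(y_1,H))\le CH^d\quad\text{if }x\in\mathcal M_X,\ |x-x_1|\le cH^\gamma.\tag{5}$$
By Assumption A and a packing argument, $\mathcal M$ is covered by $Cr^{-d_X}H^{-d}$ sets $\mathbb B(x,r)\times\mathbb B(y,H)$ whenever $r\le H^\gamma$.

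Define the tube
$$\mathcal T=\{(x,y,t):\ \tau\le t\le1,\ |y-(1-t)y_0|\le Lt/2\text{ for some }(x,y_0)\in\mathcal M\}.$$
Its complement has negligible probability. On $\mathcal T$ the network input is $(x,by/L,bt)$.

An *$(r,H)$-block of size $A$* is a smooth function $F$ that vanishes on $\mathcal T$ unless $t\lesssim H$ and satisfies
$$|\partial_x^i\partial_{(y,t)}^jF|\lesssim Ar^{-|i|}H^{-|j|}\qquad(|i|+|j|\le s+1).$$
We use two facts about blocks.

**(F1)** *If $r\le H^\gamma$, a block agrees on $\mathcal T$ with some $f\in\mathcal H$ such that $\|f\|_{\mathcal H}^2\lesssim A^2\Theta(r\wedge bH,H)$.*

Let $\ell=r\wedge bH$. In input coordinates, $\mathcal T\cap\{t\lesssim H\}$ is covered by $\widetilde{\mathcal O}(\ell^{-d_X}H^{-d}(bH/\ell)^{D+1})$ balls of radius $\ell$. Cut $F$ off smoothly outside the $\ell$-neighborhood of this set. Its derivatives of order $j$ are then $\lesssim A\ell^{-j}$. By interpolation, its squared $H^s$ norm is $\lesssim A^2\ell^{q-2s}=A^2\ell^{-\kappa}$ times the number of balls.

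**(F2)** *Let $\chi$ be an $(r,H)$-block of size one. Let $F$ be holomorphic and $\lesssim A$ on a complex neighborhood of $\mathcal T\cap\operatorname{supp}\chi$, of radius $\gtrsim r$ in $x$ and $\gtrsim H$ in $(y,t)$. Then $\chi F$ agrees on $\mathcal T$ with a block of size $A$.*

This follows from Cauchy's estimates after a cutoff inside the neighborhood.

### A.3 Holomorphic extensions

Put $\epsilon=L^{-3}$. For a complex map $G$ and weight $\rho$ on a measure space $(\mathcal U,du)$, define
$$m[G,\rho](y,t)=\frac{\int G\rho\,e^{-z\cdot z/2}du}{\int\rho\,e^{-z\cdot z/2}du},\qquad z=\frac{y-(1-t)G(u)}t,$$
where the dot product is bilinear. For real arguments this is the denoiser of $G_\#(\rho\,du)$.

**Lemma 7.** *Let $(y_1,t_1,G_1,\rho_1)$ be real, with $\rho_1\ge0$ and corresponding vector $z_1$. Suppose that $G_{1\#}du\le C\,G_{1\#}(\rho_1du)$, that $|G_1|\le C(L+|z_1|)$, and that*
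$$\int e^{-|z_1|^2/4}\rho_1du\le C,\qquad\int e^{-|z_1|^2/2}\rho_1du\ge e^{-L^2}.$$
*Let complex $(y,t,G)$ be uniformly within $C\epsilon t_1$ of $(y_1,t_1,G_1)$, and let $\rho$ be uniformly within $C\epsilon$ of $\rho_1$. Then the denominator of $m[G,\rho](y,t)$ is nonzero, and $|m[G,\rho](y,t)-y_1|\le CLt_1$.*

*Proof.* Let $\pi\propto e^{-|z_1|^2/2}\rho_1du$ be the posterior. Then $\mathbb E_\pi e^{|z_1|^2/4}\le Ce^{L^2}$, so Jensen's inequality gives $\mathbb E_\pi e^{|z_1|^2/(4L^2)}\le C$.

We have $|z-z_1|\le C\epsilon(L+|z_1|)$, and hence $|z\cdot z-|z_1|^2|\le C\epsilon(L+|z_1|)^2$. Replacing $z_1$ by $z$ therefore changes the denominator by a relative amount $O(\epsilon L^2)$. Replacing $\rho_1$ by $\rho$ changes it by a relative amount $O(\epsilon)$, by the domination hypothesis. The bound on the ratio follows in the same way from $|G-y_1|\le Ct_1(L+|z_1|)$. ∎

Take a real Schwartz kernel whose Fourier transform has compact support and equals one near zero. Let $S_r$ denote convolution in $x$ at scale $r$. Let $S^H$ denote convolution in $x$ at scale $H^\gamma$ and in $u$ at scale $H$. In a chart, we apply these operators to $g$ and $\rho$. For $r\le H^\gamma$,
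$$\begin{aligned}&|S_rG-G|\le CHr^{\alpha_X},&&|S_r\rho-\rho|\le Cr^{\alpha_X},&&|S^HG-G|\le CH^\beta,&&|S^H\rho-\rho|\le CH^\alpha,\\&|\nabla_xS_rG|\le CH/r,&&|\nabla_xS_r\rho|\le C/r,&&|\nabla_uS^HG|\le C.\end{aligned}\tag{6}$$
The $x$-derivative bounds also hold for $S^H$, with $r=H^\gamma$.

Bounded band-limited functions are entire. By Bernstein's inequality, bounds on smoothed functions, their derivatives and their differences persist, up to constants, when $|\operatorname{Im}x|\le r$. For $S^H$ they also persist when $|\operatorname{Im}u|\le H$.

Let $H_0$ be the largest power of two with $H_0^\alpha\le\epsilon^4$, so that $H_0\gtrsim1$. Fix a chart from Assumption B, centered at $(x_a,y_a)$. Call a point of $\mathcal T$ *central* if $|x-x_a|\vee|y-y_a|\le r_0/2$. Put $m^H=m[S^HG,S^H\rho]$.

**Lemma 8.** *For $H\le H_0$ there is a function $\widetilde m^H$ that differs negligibly from $m^H$ at central points with $t\le\epsilon^2H$. It is holomorphic and bounded by $C$ within distance $\epsilon^3H^\gamma$ in $x$ and $\epsilon^2H$ in $(y,t)$ of these points. On this neighborhood, $|\widetilde m^H-\widetilde m^{2H}|\lesssim H^\beta$ if $2H\le H_0$.*

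*Proof.* Fix such a point $(x_1,y_1,t_1)$, and let $y_0=G(x_1,u_1)$ witness its membership in $\mathcal T$. Take $(x,y,t)$ in the stated complex neighborhood, and put $y'=y/(1-t)$ and $\sigma=t/(1-t)$. Then $|y'-y_0|\le\epsilon H$ and $|\sigma|\le3\epsilon^2H$. For complex $|\zeta|\le\epsilon^3H^{-\alpha}$, let
$$(G_\zeta,\rho_\zeta)=\big((1-\zeta)S^H+\zeta S^{2H}\big)(G,\rho)(x,\cdot).$$
By (6), on the complex ball $|u-u_1|\le H$, these are within $C\epsilon^3H$ and $C\epsilon^3$ of $S^HG(x_1,\cdot)$ and $S^H\rho(x_1,\cdot)$. On that ball $|G_\zeta-y_0|\le CH$ and $|\rho_\zeta|\le C$. Also $|G_\zeta(u_1)-y_0|\le\epsilon H$.

The matrix $J=\nabla_uS^HG(x_1,u_1)$ is real, and $I_d\preceq J^\top J\preceq CI_d$ because the chart is a graph. For $\Phi(u)=\frac12(y'-G_\zeta(u))\cdot(y'-G_\zeta(u))$, Cauchy's estimates give
$$|\nabla\Phi(u_1)|\le C\epsilon H,\qquad\nabla^2\Phi(u)=J^\top J+O(\epsilon+|u-u_1|/H)\quad(|u-u_1|\le H/2).$$
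Thus $u\mapsto u-(J^\top J)^{-1}\nabla\Phi(u)$ is a contraction of the ball $|u-u_1|\le cH$. So $\Phi$ has a unique critical point $u^*$ in this ball. It satisfies $|u^*-u_1|\le C\epsilon H$ and is holomorphic in $(x,y,t,\zeta)$.

Define
$$\widetilde m_\zeta=\frac{\int_{|\xi|\le L}(G_\zeta\rho_\zeta)(u^*+\sigma\xi)\,e^{-\Psi(\xi)}d\xi}{\int_{|\xi|\le L}\rho_\zeta(u^*+\sigma\xi)\,e^{-\Psi(\xi)}d\xi},\qquad\Psi(\xi)=\frac{\Phi(u^*+\sigma\xi)-\Phi(u^*)}{\sigma^2}.$$
By Taylor's formula, $\Psi$ is holomorphic across $\sigma=0$ and equals $\frac12|J\xi|^2+O(\epsilon L^2)$. The integrand in the denominator is therefore $S^H\rho(x_1,u_1)e^{-|J\xi|^2/2}(1+o(1))$, uniformly. It follows that $\widetilde m_\zeta$ is holomorphic and $|\widetilde m_\zeta-y_0|\le CH$.

Set $\widetilde m^H=\widetilde m_0$. Uniqueness of $u^*$ shows that the definitions from different base points agree on overlaps, and that $\widetilde m_1=\widetilde m^{2H}$. Schwarz's lemma in $\zeta$ gives $|\widetilde m_1-\widetilde m_0|\le C\epsilon^{-3}H^{1+\alpha}$.

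Finally, at the real base point with $\zeta=0$, the function $\widetilde m^H$ is $m^H$ with both integrals restricted to $|u-u^*|\le L\sigma$. We have $\Phi(u)-\Phi(u^*)\ge|u-u^*|^2/4$ for all real $u$. For $|u-u_1|\le cH$ this follows from the Hessian bound. Elsewhere it follows from $\Phi(u^*)\le C\epsilon^2H^2$ and the fact that the first $d$ coordinates of $G_\zeta(u)$ are $u$. Since $S^H\rho\asymp1$ and $S^HG$ is Lipschitz in $u$, the omitted Gaussian tails are negligible. ∎

### A.4 Proof of Lemma 1

If $h>H_0$, then $\delta\gtrsim1$ and $f^*=0$ suffices. Otherwise we prove the following claim.

> On $\mathcal T$, the denoiser $m$ is within $\widetilde{\mathcal O}(\delta)$ of a sum of $O(L^2)$ blocks. Each is an $(r,H)$-block of size $Hr^{\alpha_X}$, with $h\le H\le1$ and $r_H\le r\le H^\gamma$. Those with $r<H^\gamma$ vanish on $\mathcal T$ unless $t\gtrsim H$.

**Step 1: comparing smoothings.** Write $m_r=m[S_rG,S_r\rho]$. Let $r\le H^\gamma$ and $H\le H_0$. Consider a point $(x_1,y_1,t_1)\in\mathcal T$ with $t_1\ge\epsilon^2H/4$, at which $(G,\rho)(x_1,\cdot)$ satisfies the hypotheses of Lemma 7.

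Interpolate linearly between $S_r$ and $S_{r/2}$ with a complex parameter $|\zeta|\le\epsilon^3r^{-\alpha_X}$. This radius exceeds $2$. For $|x-x_1|\le\epsilon^3r$, (6) shows that the interpolated map is within $C\epsilon^3H\le C\epsilon t_1$ of $G(x_1,\cdot)$. The interpolated weight is within $C\epsilon$ of $\rho(x_1,\cdot)$. Lemma 7 and Schwarz's lemma therefore give
$$|m_r-m_{r/2}|\lesssim t_1r^{\alpha_X}\tag{7}$$
on the complex neighborhood of radius $\epsilon^3r$ in $x$ and $\epsilon t_1$ in $(y,t)$.

The same argument gives two further bounds. In a graph chart with $r=H^\gamma$, it bounds $m_r-m^H$ by $\widetilde{\mathcal O}(t_1H^\alpha)$ on that neighborhood. At the base point, it bounds $m_r-m[G,\rho]$ by $\widetilde{\mathcal O}(t_1r^{\alpha_X})$.

We will telescope over $r=H^\gamma,H^\gamma/2,\dots$ until $r\le r_H$. When $t_1\lesssim H$, the remainder is $\lesssim Hr_H^{\alpha_X}=\delta$.

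**Step 2: small noise.** Let $\chi$ be smooth, equal to one on $(-\infty,1/2]$ and zero on $[1,\infty)$. Put $\chi_H(t)=\chi(t/(\epsilon^2H))$. A fixed finite smooth partition of unity in $(x,y)$ reduces the treatment of $\chi_{H_0}m$ to central points of one chart.

At such points with $t\le\epsilon^2H_0$, the hypotheses of Lemma 7 hold, by (5) and the graph form of the chart. Moreover, $m-m[G,\rho]$ is negligible. Indeed, the two measures agree on $\mathbb B(y_a,r_0)$, while $|z|\ge c\epsilon^{-2}$ outside this ball and both denominators are at least $e^{-L^2}$.

Summation by parts over powers of two gives
$$\chi_{H_0}m=\chi_{H_0}m^{H_0}+\sum_{h\le H<H_0}\chi_H(m^H-m^{2H})+\sum_{h<H\le H_0}(\chi_H-\chi_{H/2})(m-m^H)+\chi_h(m-m^h).$$

- By Lemma 8 and (F2), the first term and the terms of the first sum are $(H^\gamma,H)$-blocks of size $H^\beta$, up to negligible errors.
- In the second sum, $\epsilon^2H/4\le t\le\epsilon^2H$. Write $m-m^H=(m-m_{H^\gamma})+(m_{H^\gamma}-m^H)$. Step 1 and (F2) turn this into blocks of the claimed form, with an error $\lesssim\delta$.
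- For the last term, choose a power of two $H\le h$ with $\epsilon^2H/2\le t\le\epsilon^2H$. Step 1 gives $|m-m^H|\lesssim H^\beta$. Telescoping Lemma 8 from $H$ to $h$ gives $|m^H-m^h|\lesssim\delta$.

**Step 3: large noise.** It remains to treat $(1-\chi_{H_0})m$. By a partition of unity in $x$, we may assume $|x-x_0|\le c$ for some $x_0\in\mathcal M_X$.

Take charts $(G_a,\rho_a)$ centered at $(x_0,y_a)$, where the $y_a$ form an $r_0/8$-net of $\operatorname{supp}\mu^*_{Y|x_0}$. Take smooth $\psi_a\ge0$ supported in $\mathbb B(y_a,r_0/2)$, with sum one on $\bigcup_a\mathbb B(y_a,r_0/4)$. Let $\mathcal U$ be the disjoint union of the sets $\{u:|G_a(x_0,u)-y_a|<3r_0/4\}$. On the $a$th set, put $G=G_a$ and $\rho=\psi_a(G_a)\rho_a$.

For $x\in\mathcal M_X$ within $c$ of $x_0$, we then have
$$\mu^*_{Y|x}=G(x,\cdot)_\#(\rho\,du),\qquad G(x,\cdot)_\#du\le C\mu^*_{Y|x}.$$
The map $G$ is bounded, and the bounds on $S_r$ in (6) still hold. Hence Lemma 7 and Step 1 apply with $H=H_0$. Since $H_0\gtrsim1$, the differences (7) and the leading term $m_{H_0^\gamma}$ give blocks of the claimed sizes. This proves the claim.

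**Step 4: norms.** Let $f^*$ be the sum of the functions given by (F1) for those blocks that do not vanish on $\mathcal T\cap\{t\in I\}$.

A block with $r\ge bH$ has squared norm
$$\lesssim H^{2\beta}\Theta(bH,H)=b^{-d_X-\kappa}H^{2\beta-d-d_X-\kappa}\le\delta^2T_h\le\delta^2T,$$
by Assumption C. This covers all blocks with $r=H^\gamma$, which are the only ones needed without a covariate.

A block with $r<bH$ has squared norm
$$\lesssim\delta^2(r/r_H)^{2\alpha_X}\Theta(r,H)\le\delta^2T_H,$$
since $2\alpha_X\le d_X+\kappa+D+1$. It is included only if $H\lesssim\sup I$, in which case $T_H\lesssim T$.

Finally, $f^*$ is polynomially bounded in $n$, so the error off $\mathcal T$ is negligible. ∎

## Appendix B: Generalization Error

### B.1 Proof of Lemma 2

Let $\omega=(x_1,y_1)$ and $z=(y-(1-t)y_1)/t$. Since $|e|^2\le CT\|e\|_T^2$ everywhere, the region $|z|>L/2$ contributes negligibly.

Let $p_{y'}$ be the training density of $(Y_t,t)$ given $Y=y'$. On $E_H=\{H/2\le t\le H,\ |z|\le L\}$, we have $p_{y'}\ge cp_{y_1}$ whenever $|y'-y_1|\le H/L$. By (5), the density $p(\cdot\mid x)$ of $(Y_t,t)$ given $X=x$ therefore satisfies
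$$p(\cdot\mid x)\gtrsim H^dp_{y_1}\ \text{ on }E_H,\qquad\text{if }x\in\mathcal M_X,\ |x-x_1|\le c(H/L)^\gamma.\tag{8}$$
In configuration 3, this gives $\int_{E_H}|e|^2dP_\omega\lesssim H^{-d}\|e\|_{L^2(P)}^2$ for each $H>h$. It remains to treat configuration 1, and the range $t\le h$ in configurations 2 and 3.

Write $x_1=\varphi(\xi_1)$. Let $\tilde e$ be $e$ in input coordinates, composed with $\varphi$ in its first argument. By Lemma 6 and the trace and extension theorems, we may regard $\tilde e$ as a function on $\mathbb R^{d_X+D+1}$ with
$$\|\tilde e\|_{H^{s'}}\le C\|e\|_{\mathcal H},\qquad s'=(d_X+D+1+\kappa)/2.$$
On any cube $R$ of side $\ell$, Sobolev embedding and the Bramble–Hilbert lemma [22] give a polynomial $\mathsf p$ of degree less than $s'$ with
$$\sup_R|\tilde e-\mathsf p|^2\le C\ell^\kappa|\tilde e|_{s',R}^2.\tag{9}$$
Here $|\cdot|_{s',R}$ is the top-order Sobolev–Slobodeckij seminorm. Its square is superadditive over disjoint cubes.

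*A band $[H/2,H]$.* Tile the band, in the coordinates $(by/L,bt)$, by cubes $Q$ of side $\ell\asymp r_H/L^{\gamma+4}$. Keep the cubes that meet $\{|z|\le L/2\}$. They lie in $E_H$, and on each of them $p_{y_1}$ is constant up to a bounded factor. Also $P_\omega(Q)\lesssim(\ell/bH)^{D+1}$.

Let $Q_0\subset[0,1]^{d_X}$ be a cube of side $\ell$ containing $\xi_1$. By (8) and Assumption A,
$$\sum_QP_\omega(Q)\operatorname{avg}_{Q_0\times Q}|\tilde e|^2\lesssim N_H\|e\|_{L^2(P)}^2.\tag{10}$$
By (9) and the equivalence of norms on polynomials,
$$\sup_{Q_0\times Q}|\tilde e|^2\le C\operatorname{avg}_{Q_0\times Q}|\tilde e|^2+C\ell^\kappa|\tilde e|^2_{s',Q_0\times Q}.$$
Multiply by $P_\omega(Q)$ and sum over $Q$. Since $r_H^\kappa(r_H/bH)^{D+1}=N_H/T_H$, we obtain $\int|e|^2dP_\omega\lesssim N_H\|e\|_T^2$.

*The range $t\le h$.* Use the tiling with $H=h$, and pick a cube $Q$ that meets $\{z=0\}$. Then $P_\omega(Q)\gtrsim1$, so (10) bounds the average of $|\tilde e|^2$ over $Q_0\times Q$ by $\widetilde{\mathcal O}(N_h\|e\|^2_{L^2(P)})$.

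The set $Q_0\times\{t\le h,\ |z|\le L/2\}$ and the cube $Q_0\times Q$ both lie in one cube $R$ of side $Cr_h$. The ratio of the sides is $\widetilde{\mathcal O}(1)$. So the supremum of $|\mathsf p|^2$ on $R$ is $\lesssim$ its average on $Q_0\times Q$. By (9),
$$\sup_R|\tilde e|^2\lesssim N_h\|e\|_{L^2(P)}^2+r_h^\kappa\|e\|_{\mathcal H}^2=N_h\|e\|_T^2 .$$

The second inequality of the lemma follows by bounding $t$ by $H$, or by $h$, on each range. ∎

### B.2 Proof of Lemma 3

Absorb the logarithmic factors of Lemma 2 into $N$ and $N'$, so that $N\le n/L^3$. Give $\mathcal H$ the norm $\|\cdot\|_T$, and let $\Sigma_\omega$ be the operator of the quadratic form $\int|e|^2dP_\omega$. Then
$$\|\Sigma_\omega\|\le N,\qquad\|\mathbb E\Sigma_\omega\|\le1,\qquad\operatorname{tr}\Sigma_\omega\le CT.$$

We use the following inequality from [20]. Let $A_i$ be i.i.d. centered symmetric matrices with $\lambda_{\max}(A_i)\le1$, $\|\mathbb EA_i^2\|\le N$ and $\operatorname{tr}\mathbb EA_i^2\le N\bar k$. Then
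$$\mathbb P\Big(\lambda_{\max}\Big(\frac1n\sum_iA_i\Big)>\sqrt{\frac{2Nu}n}+\frac u{3n}\Big)\le\frac{\bar ku}{e^u-u-1}.$$
The bound is dimension-free, so it extends to trace-class operators by finite-dimensional compression.

Apply it to $\mathbb E\Sigma_\omega-\Sigma_{(X_i,Y_i)}$, with $\bar k=CT$ and $u=n/(50N)$. Outside an event of negligible probability,
$$\|e\|_{L^2(P_n)}^2+\|e\|_{\mathcal H}^2/T\ge\tfrac12\|e\|_T^2\qquad\text{for all }e\in\mathcal H.$$

Take $f^*$ from Lemma 1. For $\omega=(x_1,y_1)$ define the functional $\Xi_\omega(e)=\int\langle e,y_1-f^*\rangle dP_\omega$, and let $\Xi$ be its sample average. With $e=\bar f_T-f^*$, inequality (4) reads
$$\|e\|_{L^2(P_n)}^2+\|e\|_{\mathcal H}^2/T\le2\Xi(e)+\|f^*\|_{\mathcal H}^2/T.$$
Hence $\|e\|_T^2\le C(\|\Xi\|_*^2+\|f^*\|^2_{\mathcal H}/T)$, where $\|\cdot\|_*$ is the dual norm.

The mean of $\Xi_\omega$ is $\langle\cdot,m-f^*\rangle_{L^2(P)}$, whose norm is $\lesssim\delta$. By Lemma 2 and the Cauchy–Schwarz inequality,
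$$\|\Xi_\omega\|_*^2\le2N'\int t^{-2}|y_1-m|^2dP_\omega+2N\int|m-f^*|^2dP_\omega.$$
The first integral has mean at most $1+D$, because $m$ predicts $Y$ at least as well as $Y_t$ does. The second has mean $\lesssim\delta^2$. By independence, $\mathbb E\|\Xi\|_*^2\lesssim\delta^2+N'/n$.

Projection by $\Pi$ does not increase the distance to $m$, and it bounds the error on the exceptional event. ∎

## Appendix C: Training and Sampling Errors

### C.1 Proof of Lemma 4

Index the iterates by the step $j\le T/\eta$, and put $e_j=f_j-\bar f_j$. Inequality (4) with $f^*=0$ gives $\|\bar f_j\|_{\mathcal H}\le\sqrt T$.

We argue up to the first step at which $\|e_j\|_\infty>1$. Until then all residuals are at most $C\sqrt T$. So each neuron stays within $\Delta=CT^{3/2}M^{-1/2}$ of its initial value.

For parameters $\theta,\theta'$ in this region, and all $v,v'\in\mathbb B$,
$$\|\nabla_\theta f_\theta(v)\,\nabla_\theta f_{\theta'}(v')^\top-K(v,v')I_D\|\le\varepsilon:=C(\Delta+M^{-1/3}),$$
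outside an event of negligible probability. To see this, note that the contribution of each neuron changes by $O(\Delta)$ from its initial value. The only exception is when $k=1$ and $|w_l\cdot\tilde v|\le C\Delta$ or $|w_l\cdot\tilde v'|\le C\Delta$, which has probability $O(\Delta)$ at initialization. Both the fraction of exceptional neurons and the initial kernel are averages over bounded semialgebraic classes of fixed complexity. By the Vapnik–Chervonenkis inequality, they are uniformly within $CM^{-1/3}$ of their means.

Let $\widehat\Sigma e=\int K(\cdot,v)e(v)\,dP_n$. Integrating the gradient of the network along each update gives
$$e_{j+1}=(\mathrm{Id}-\eta\widehat\Sigma)e_j+\eta\zeta_j+\eta R_j,\qquad\|R_j\|_\infty\le C\varepsilon\sqrt T.$$
Here the $\zeta_j$ are martingale differences in $\mathcal H$ with norm at most $C\sqrt T$. We set them to zero after the stopping step.

The operator $\mathrm{Id}-\eta\widehat\Sigma$ is a contraction on $\mathcal H$ and on $L^2(P_n)$. The identity
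$$(\mathrm{Id}-\eta\widehat\Sigma)^j=\mathrm{Id}-\eta\widehat\Sigma\sum_{i<j}(\mathrm{Id}-\eta\widehat\Sigma)^i$$
shows that its powers have norm at most $CT$ on bounded functions. So the terms $R_j$ contribute at most $C\varepsilon T^{5/2}$.

A sum of Hilbert-valued martingale differences with norms at most $c_i$ exceeds $u$ in norm with probability at most $2\exp(-u^2/(2\sum c_i^2))$ [21]. With a union bound over $j$, the terms $\zeta_j$ contribute at most $CT\eta^{1/4}$, outside an event of negligible probability.

For $C_1$ large, the total is at most $1/n$. In particular the stopping step is never reached. ∎

### C.2 Proof of Lemma 5

Let $\lambda_j=(2^j-1)^2$, which corresponds to $t=2^{-j}$, and let $\Lambda$ correspond to $t=\tau$. Put $U_\lambda=V_\lambda/\lambda$ and $U_0=0$. Let $\mathbb Q_j$ be the path law that uses the true drift up to $\lambda_j$ and the estimated drift afterwards. The first of these laws outputs $\widehat\nu$. The last outputs $Y+\Lambda^{-1/2}Z$, which is within $C\tau$ of $\nu$ in $W_1$.

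Along the true process, $m_\nu-U_\lambda=-\lambda^{-1/2}\mathbb E[Z\mid V_\lambda]$. So projecting the drift adds only a negligible amount to its mean squared error. Since $|d\lambda|\le2t^{-3}dt$, Girsanov's theorem gives, up to a negligible term,
$$\mathrm{KL}(\mathbb Q_{j+1}\|\mathbb Q_j)\le C4^j\int_{2^{-j-1}}^{2^{-j}}\mathbb E|\widehat m-m_\nu|^2\,\frac{dt}t .$$

For $\lambda\ge1$ we have $dU=\lambda^{-1}((\text{drift}-U)\,d\lambda+dB)$, and $\text{drift}-U$ has $L^2$ norm at most $CL\lambda^{-1/2}$. Also $\mathbb E|U_1|^2\le C$. Hence, for a 1-Lipschitz $\psi$, the variable $\Gamma=\psi(U_\Lambda)-\psi(U_{\lambda_j})$ has $L^2$ norm at most $CL2^{-j}$ under both $\mathbb Q_j$ and $\mathbb Q_{j+1}$.

The law of $U_{\lambda_j}$ is the same under both. By the Cauchy–Schwarz inequality, and since squared Hellinger distance is at most KL,
$$|\mathbb E_{\mathbb Q_{j+1}}\psi(U_\Lambda)-\mathbb E_{\mathbb Q_j}\psi(U_\Lambda)|=|\mathbb E_{\mathbb Q_{j+1}}\Gamma-\mathbb E_{\mathbb Q_j}\Gamma|\le CL2^{-j}\sqrt{\mathrm{KL}(\mathbb Q_{j+1}\|\mathbb Q_j)}.$$
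Sum over the $O(L)$ values of $j$. ∎

## Appendix D: Proofs of the Theorems

By Lemma 4, replacing $\Pi\bar f_T$ by $\Pi f_T$ costs $O(n^{-2})$ in mean squared error. The log-uniform law on $I$ agrees with $dt/t$ up to a logarithmic factor.

### D.1 Proof of Theorem 1

Let $h\le1$ be a power of two with $h\asymp T^{-1/(d+\kappa)}$.

*Proof of (2).* Let $m_n$ be the denoiser of $\mu_n$, and let $\mathcal T_n\subset\mathcal T$ be the tube around the training points. Apply Lemma 7 with the uniform law on $\{1,\dots,n\}$ as $(\mathcal U,du)$ and $\rho_1=1$. It shows that $m_n-y$ is holomorphic and $\lesssim t$ within complex distance $\epsilon t$ of each point of $\mathcal T_n$. Consider
$$y+\sum_{h<H\le2}\big(\chi(t/H)-\chi(2t/H)\big)(m_n-y),$$
where $H$ runs over powers of two. On $\mathcal T_n$, this function is within $\widetilde{\mathcal O}(h)$ of $m_n$. By the argument for (F2), each summand agrees there with an $(H,H)$-block of size $H$. By (F1), the whole function agrees on $\mathcal T_n$ with some $f^*$ such that
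$$\|f^*\|_{\mathcal H}^2\lesssim1+\sum_HH^{2-d-\kappa}\lesssim h^2T.$$
Now $2\widehat{\mathcal L}(f)$ equals $\|f-m_n\|_{L^2(P_n)}^2$ plus a constant. So (4) gives $\|\bar f_T-m_n\|_{L^2(P_n)}\lesssim h$. Lemma 5 with $\nu=\mu_n$ proves (2).

*Proof of (1).* If $h^{-d}\le n/L^C$, Lemmas 3 and 5 in configuration 3 give
$$\mathbb EW_1(\widehat\mu_T,\mu^*)\lesssim h^\beta+n^{-1/2}(h^{1-d/2}\vee1),$$
which is (1) in this range. Otherwise $h\lesssim n^{-1/d}$. The covering bound of Section A.2 and the standard dyadic partition argument [24] give $\mathbb EW_1(\mu_n,\mu^*)\lesssim n^{-1/d}\vee n^{-1/2}$. Combining this with (2) gives (1).

*Proof of (3).* Put $\varrho=n^{-1/d}/L$. By (5), the $2\varrho$-neighborhood of the training set has $\mu^*$-mass at most $CL^{-d}$. Test against $1/\varrho$-Lipschitz functions of the distance to the training set. This gives
$$1-\varrho^{-1}\mathbb EW_1(\widehat\mu_T,\mu_n)\le\mathrm{Copy}(T)\le CL^{-d}+\varrho^{-1}\mathbb EW_1(\widehat\mu_T,\mu^*).$$
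For $d\ge3$ and $C$ large, (1) is $o(\varrho)$ in the first regime of (3), and (2) is $o(\varrho)$ in the second. ∎

### D.2 Proof of Theorem 2

Choose a power of two $h$ with $\delta=h^\beta\asymp\delta_n$. The quantity
$$H^2N_H=H^{2-d+d_X/\alpha_X}\,\delta^{-d_X/\alpha_X}$$
is monotone in $H$. At $H=1$ it is at most $Cn\delta^2$, by the first term of $\delta_n$. At $H=h$ it is at most $Cn\delta^2$, by the second term. Thus, for all $H\in[h,1]$,
$$H^2N_H\le Cn\delta^2,\qquad N_H\le Cnh^{2\alpha}.$$

The second bound verifies the hypothesis of Lemma 3. It also gives $b\ge r_H\ge1/n$ and $T_H\le n^{D+\kappa+2}$. So configurations 1 and 2 occur among the candidates, after rounding. By Lemma 3, each dyadic band therefore has a candidate with expected mean squared error $\lesssim\delta^2$.

For any candidate $\widehat m$, the held-out excess loss $W=|\widehat m-Y|^2-|m-Y|^2$ satisfies
$$|W|\le4,\qquad\mathbb EW=\mathbb E|\widehat m-m|^2,\qquad\mathbb EW^2\le16\,\mathbb EW,$$
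conditionally on the training. Apply Bernstein's inequality and a union bound over the $O(L^4)$ candidates. In expectation, the selected candidate has error at most twice the best one, plus $CL/n$. This is again $\lesssim\delta^2$.

Sum over the $O(L)$ bands, apply Lemma 5 for each $x$, and use Jensen's inequality. ∎

## References

1. R. Tang, L. Lin and Y. Yang. Conditional diffusion models are minimax-optimal and manifold-adaptive for conditional distribution estimation. ICLR, 2025.
2. K. Oko, S. Akiyama and T. Suzuki. Diffusion models are minimax optimal distribution estimators. ICML, 2023.
3. R. Tang and Y. Yang. Adaptivity of diffusion models to manifold structures. AISTATS, 2024.
4. I. Azangulov, G. Deligiannidis and J. Rousseau. Convergence of diffusion models under the manifold hypothesis in high-dimensions. Preprint, 2024.
5. G. Fu, T. Suzuki, W. S. Lee and A. Nitanda. Intrinsic Wasserstein rates for score-based generative models on smooth manifolds. arXiv:2605.15822.
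6. T. Bonis, T. M. Pham Ngoc and V. C. Tran. Optimal score function estimation via derivative constraints. arXiv:2606.19084.
7. R. Tang and Y. Yang. Minimax optimal rates for regression on manifolds and distributions. arXiv:2506.07504.
8. V. Divol. Measure estimation on manifolds: an optimal transport approach. Probab. Theory Related Fields, 2022.
9. Y. Han, M. Razaviyayn and R. Xu. Neural network-based score estimation in diffusion models: optimization and generalization. arXiv:2401.15604.
10. W. Huang et al. Provably learning diffusion models under the manifold hypothesis: collapse and refine. arXiv:2605.20235.
11. T. Bonnaire, R. Urfin, G. Biroli and M. Mézard. Why diffusion models don't memorize. arXiv:2505.17638.
12. A. Favero, A. Sclocchi and M. Wyart. Bigger isn't always memorizing. arXiv:2505.16959.
13. P. Marion and Y.-H. Wu. Understanding diffusion models requires rethinking (again) generalization. arXiv:2605.06077.
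14. H. Latourelle-Vigeant, S. Chewi, A.-A. Pooladian, J. Sous and T. Misiakiewicz. Generalization, memorization, and overfitting for diffusion models trained in the lazy high-dimensional regime. arXiv:2608.23938.
15. R. Urfin, T. Bonnaire, G. Biroli and M. Mézard. First learn, then memorize. arXiv:2609.35377.
16. A. Jacot, F. Gabriel and C. Hongler. Neural tangent kernel. NeurIPS, 2018.
17. F. Bach. Breaking the curse of dimensionality with convex neural networks. JMLR, 2017.
18. A. Caponnetto and E. De Vito. Optimal rates for the regularized least-squares algorithm. Found. Comput. Math., 2007.
19. A. Montanari. Sampling, diffusions, and stochastic localization. Preprint, 2023.
20. D. Hsu, S. Kakade and T. Zhang. Tail inequalities for sums of random matrices that depend on the intrinsic dimension. Electron. Commun. Probab., 2012.
21. I. Pinelis. Optimum bounds for the distributions of martingales in Banach spaces. Ann. Probab., 1994.
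22. T. Dupont and R. Scott. Polynomial approximation of functions in Sobolev spaces. Math. Comp., 1980.
23. A. Stéphanovitch, E. Aamari and C. Levrard. Generalization bounds for score-based generative models: a synthetic proof. Preprint, 2025.
24. J. Weed and F. Bach. Sharp asymptotic and finite-sample rates of convergence of empirical measures in Wasserstein distance. Bernoulli, 2019.
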